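\documentclass[12pt, reqno]{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\bE{\mathbf{E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Cov}{Cov}

\title{Random Lipschitz functions on expanders and nonamenable graphs via cluster reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a uniformly random $M$-Lipschitz function on any bounded degree expander is flat. At a typical vertex its distance from the median, in units of $M$, has a double exponential tail, and its range is $O(M\log\log n)$. The expansion may be arbitrarily weak, and the constants do not depend on $M$.

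On reversible nonamenable graphs of bounded degree, which include the regular hyperbolic triangulations and all nonamenable Cayley graphs, we prove that uniform $1$-Lipschitz functions with zero boundary condition are localized with a double exponential tail, and that their high level sets do not percolate. This answers a question of Ray. In the opposite direction, we construct a nonamenable graph of bounded degree on which they are delocalized.
\end{abstract}

\section{Introduction and main results}

Uniform Lipschitz functions are among the simplest random surfaces, and the question of whether they are flat or rough on a given graph goes back to Benjamini, H\"aggstr\"om and Mossel \cite{BHM}. On standard planar lattices they are rough \cite{CPST,GM}. On graphs which expand they are expected to be flat, but the known proofs for Lipschitz functions need strong expansion or a tree structure. In his work on double dimers, Ray \cite{Ray} showed that the dimer height function on a nonamenable triangulation has a double exponential tail and that its high level sets do not percolate. He pointed out that for uniform Lipschitz functions on the same graphs even localization is open. Our goal is to prove flatness with no assumption on the strength of the expansion, on finite and on infinite graphs.

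Let $G=(V,E)$ be a graph and $M\ge1$ an integer. A function $h:V\to\Z$ is \textbf{$M$-Lipschitz} if $|h(u)-h(v)|\le M$ for every edge $uv$. It is a \textbf{homomorphism} if $|h(u)-h(v)|=1$ for every edge; in this case $G$ is bipartite and we set $M=1$. We write $B(S,r)$ for the set of vertices within distance $r$ of $S$, and $\partial S=B(S,1)\setminus S$. A finite set $S$ is \textbf{$\alpha$-expanding} if $|\partial S|\ge\alpha|S|$. A connected graph on $n$ vertices is an \textbf{$\alpha$-expander} if all sets of at most $n/2$ vertices are $\alpha$-expanding. An infinite connected graph is \textbf{$\alpha$-nonamenable} if all its finite sets are.

Throughout, degrees are at most $\Delta$, where $\Delta\ge2$, and $\alpha\in(0,1]$. The letters $C,c$ denote positive constants which depend only on $\alpha$ and $\Delta$, and may change from line to line. On a finite connected graph, a uniform Lipschitz function or homomorphism is normalized to vanish at some vertex. Its law modulo constants does not depend on this vertex. We write $\med(h)$ for a median of the values of $h$.

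\begin{thm}\label{thm:expander}
Let $G$ be an $\alpha$-expander with $n\ge3$ vertices, and let $h$ be a uniform $M$-Lipschitz function or a uniform homomorphism on $G$. Then for all $t\ge0$,
\[
\frac1n\sum_{v\in V}\P\big(|h(v)-\med(h)|\ge tM\big)\le C\exp(-e^{ct}).
\]
In particular, $\max h-\min h\le CM\log\log n$ with probability at least $1-1/n$.
\end{thm}

If $G$ is vertex-transitive, the tail bound holds at every vertex. Since the constants do not depend on $M$, letting $M\to\infty$ gives the same result for uniform real valued Lipschitz functions. The order $\log\log n$ cannot be improved: Benjamini, Yadin and Yehudayoff \cite{BYY} proved a matching lower bound for homomorphisms.

Conclusions of this form were first obtained by Peled, Samotij and Yehudayoff \cite{PSY} for regular graphs whose expansion is very strong in terms of $M$. Their hypothesis was relaxed by Krueger, Li and Park \cite{KLP}. These results do not apply to $1$-Lipschitz functions on cubic expanders, or to expanders of any fixed degree once $M$ is large. Recently Dong and Park \cite{DP} bounded the range by $O(\log\log n)$ for homomorphisms of $d$-regular bipartite graphs whose nontrivial eigenvalues are at most $(1-\delta)d$. For homomorphisms of regular graphs, the last assertion of Theorem \ref{thm:expander} therefore overlaps with their work. All three papers allow the degree to grow with $n$, which we do not.

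Theorem \ref{thm:expander} is deduced from the following estimate with boundary conditions.

\begin{thm}\label{thm:dirichlet}
Let $\Lambda$ be a finite set of vertices all of whose subsets are $\alpha$-expanding. Let $h$ be a uniform $M$-Lipschitz function or homomorphism on $\Lambda\cup\partial\Lambda$ with prescribed nonpositive values on $\partial\Lambda$. If $t\ge C$ and $A\subset\Lambda$ satisfies $|\Lambda|\le\exp(e^{ct})|A|$, then
\[
\P(h\ge tM\text{ on }A)\le\exp(-e^{ct}|A|).
\]
\end{thm}

For a single vertex this gives a double exponential tail once $t\ge C\log\log|\Lambda|$. Our next result removes this restriction for reversible random rooted graphs, which is the setting of \cite{Ray} (see Section \ref{sec:rev}). Planarity is not needed. Let $\mu_\Lambda$ be the uniform measure on $1$-Lipschitz functions which vanish outside the finite set $\Lambda$.

\begin{thm}\label{thm:reversible}
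Let $(\Gamma,\rho)$ be a reversible random rooted graph which is almost surely $\alpha$-nonamenable. Then for all $t\ge0$,
\[
\E\Big[\sup_\Lambda\mu_\Lambda(|h(\rho)|\ge t)\Big]\le C\exp(-e^{ct}).
\]
Furthermore, there is $k=k(\alpha,\Delta)$ such that almost surely, under every subsequential limit of $\mu_\Lambda$, the set $\{|h|>k\}$ has no infinite component.
\end{thm}

Conditioning on the value of the isoperimetric constant preserves reversibility. Hence $h(\rho)$ is tight, that is, the height function is \textbf{localized}, on almost every sample of any reversible nonamenable graph of bounded degree. For Cayley graphs, and for the regular triangulations of degree at least $7$, the expectation can be dropped. Localization was previously known on regular trees \cite{PSYtree} and on nonamenable graphs with a large isoperimetric constant \cite{BKRS}; see \cite{HS} for more general trees.

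The tail bound for dimers in \cite{Ray} does not use reversibility, so one might expect that nonamenability is enough in Theorem \ref{thm:reversible}. Comparison with the Gaussian free field even suggests that transience is enough. Both expectations are false.

\begin{thm}\label{thm:example}
There is a nonamenable graph $\Gamma$ of bounded degree, quasi-isometric to the hyperbolic plane, and a vertex $\rho$, such that for all $R\ge2$ and all finite $\Lambda\supset B(\rho,R)$,
\[
\sup_{x\in\Z}\mu_\Lambda(h(\rho)=x)\le\frac{C}{\sqrt{\log R}}.
\]
\end{thm}

Heller and Spinka \cite{HS} gave a transient graph with delocalized Lipschitz functions, using unbounded degrees. We borrow from them the idea of forcing heights to agree by means of many common neighbours. Our example also shows that the restriction on $t$ in Theorem \ref{thm:dirichlet} has the right order (Remark \ref{rmk:sharp}).

\subsection{Outline of the proof}

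A Peierls argument flattens a hill and compares the entropy gained with the number of possible hills. When the expansion is weak, there are too many hills. We never count them. Instead we follow two clusters: the cluster $U_k$ of $A$ above level $k$, and the cluster $W_k$ of the boundary below level $k$.

The first observation is that $U_k$ and $W_{k-4M}$ rarely come close to each other in many places. Reflecting the top of the hill about the level $k-2M$ turns it into a crater. Now both clusters are low and can be explored first. What remains is a rim which has to block every path between them. The FKG inequality shows that each path of length $\ell$ passes under the rim with conditional probability at least $c^\ell$. Joining large sets along many short disjoint paths is familiar from percolation \cite{AKS,ABS}.

The second observation is that a vertex within distance $\ell$ of $U_k$ belongs to $U_{k-5M}$ or to $W_{k-4M}$ with probability at least $c/\ell$. This is a reflection principle. By the first observation the second alternative is rare, so the cluster tends to swallow a good part of its $\ell$-neighbourhood. We can take $\ell$ of order $\log(|U_k|/|A|)$. Expansion then raises the ratio $|U_k|/|A|$ to the power $1+\eps$ each time the level drops by $5M$. This proves Theorems \ref{thm:expander} and \ref{thm:dirichlet} in Section \ref{sec:finite}.

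On an infinite graph, such growth is not by itself a contradiction. In Section \ref{sec:infinite} we use reversibility and a spectral gap to show that the sizes of high clusters have a polynomial tail, which is enough. In Section \ref{sec:example} we build a graph out of rigid annuli which alternately prefer integer and half-integer heights. The height must then change from each annulus to the next, and the signs of the changes are independent.

\section{Background}

\subsection{Monotonicity}

We use two standard consequences of the four functions theorem \cite{AD}.
\begin{itemize}
\item (FKG inequality) Suppose a finitely supported probability measure on $\Z^V$, with $V$ finite, satisfies $\P(f\vee g)\P(f\wedge g)\ge\P(f)\P(g)$. Then increasing functions are positively correlated.
\item (Holley's inequality) Let $\Omega,\Omega'\subset\Z^V$ be finite and nonempty. Suppose that $f\wedge g\in\Omega$ and $f\vee g\in\Omega'$ whenever $f\in\Omega$ and $g\in\Omega'$. Then the uniform measure on $\Omega'$ stochastically dominates that on $\Omega$.
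\end{itemize}
Maxima and minima of $M$-Lipschitz functions are $M$-Lipschitz. The same holds for homomorphisms with a prescribed parity at each vertex. Parities will always be fixed by the boundary condition, and up to the end of Section \ref{sec:finite} the words \textbf{height function} refer to either model.

\begin{lemma}\label{lem:low}
Let $r\in\Z$. Suppose that each vertex $v$ of a finite graph is given a set $J_v$, which is either $\Z$ or a bounded interval with midpoint at most $r$. Let $h$ be uniform on the set $\Omega$ of height functions with $h(v)\in J_v$ for all $v$, assumed finite and nonempty. If $J_v=\Z$ for all $v\in Y$, then
\[
\P(h<r-M/2\text{ on }Y)\ge p^{|Y|},\qquad\text{where }p:=2^{-\Delta}/5 .
\]
\end{lemma}

\begin{proof}
By the FKG inequality we may assume that $Y=\{v\}$. Each endpoint of $2r-J_u$ is at least the corresponding endpoint of $J_u$. By Holley's inequality, $2r-h$ stochastically dominates $h$. Hence $\P(h(u)\le r)\ge1/2$ for every $u$. By the FKG inequality, all neighbours of $v$ have height at most $r$ with probability at least $2^{-\Delta}$.

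Condition on such heights. In the Lipschitz case $h(v)$ is uniform on an interval whose endpoints are at most $r-M$ and $r+M$ respectively. So $h(v)<r-M/2$ with probability at least $\lceil M/2\rceil/(2M+1)\ge1/5$. For homomorphisms, $h(v)\le r-1$ with probability at least $1/2$.
\end{proof}

\subsection{Cluster reflections}

The following transformation originates in Monte Carlo algorithms \cite{EHMPS}. It was used for Lipschitz surfaces by Cohen-Alloro and Peled \cite{CP}. Let $k\in\frac12\Z$, or $k\in\Z$ for homomorphisms. An edge $uv$ is
\[
\textbf{above $k$}\ \text{ if }h(u)+h(v)>2k+M,\qquad
\textbf{below $k$}\ \text{ if }h(u)+h(v)<2k-M,
\]
and \textbf{free at $k$} otherwise. The \textbf{$k$-clusters} are the components left after deleting the free edges. To \textbf{reflect} a set about $k$ is to replace $h$ by $2k-h$ on that set.

\begin{lemma}\label{lem:reflect}
Let $h$ be a height function.
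\begin{enumerate}[a.]
\item Both ends of an edge above $k$ have height greater than $k$, and both ends of an edge below $k$ have height less than $k$. So the sign of $h-k$ is constant on each $k$-cluster. Both ends of a free edge have height in $[k-M,k+M]$.
\item Reflecting a union of $k$-clusters about $k$ gives a height function with the same $k$-clusters. In particular, reflecting the $k$-clusters which meet a fixed set is an involution.
\item If $h(u)<k$, then $uv$ fails to be below $k$ exactly when $h(v)\in[2k-M-h(u),\,h(u)+M]$. This interval has midpoint $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items a and c follow from $|h(u)-h(v)|\le M$. For item b, consider the two numbers $|h(u)-h(v)|$ and $|h(u)+h(v)-2k|$. Reflecting both ends of $uv$ preserves them, and reflecting one end exchanges them. The latter only happens on free edges, where both are at most $M$ (and both equal $1$ for homomorphisms).
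\end{proof}

\subsection{Reversible random graphs}\label{sec:rev}

A random rooted graph $(\Gamma,\rho)$ is \textbf{reversible} if $(\Gamma,\rho,X_1)$ and $(\Gamma,X_1,\rho)$ have the same law, where $X_1$ is a uniform neighbour of $\rho$; see \cite{AL}. A property which holds almost surely at the root then holds almost surely at every vertex. Suppose that marks $\xi$ are sampled from a law which depends equivariantly on the unrooted graph $\Gamma$. Then $(\Gamma,\rho,\xi)$ is again reversible.

Let $\cH$ be the $L^2$ space of its law. For $f\in\cH$ we abbreviate $f(\Gamma,x,\xi)$ to $f_x$. The random walk operator $P$, which averages $f$ over the neighbours of the root, is a self-adjoint contraction of $\cH$. We set
\[
\cE(f)=\langle f,(I-P)f\rangle=\tfrac12\E[(f_\rho-f_{X_1})^2],\qquad H_u=e^{-u(I-P)}.
\]

We need two standard heat kernel bounds. On an $\alpha$-nonamenable graph, Cheeger's inequality \cite[Chapter 6]{LP} gives
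\begin{equation}\label{eq:cheeger}
P^n(x,y)\le\sqrt\Delta\,\beta^n\qquad\text{for some }\beta=\beta(\alpha,\Delta)<1.
\end{equation}
Next, let $K$ be any connected set of vertices, and let $Q$ be the lazy simple random walk with all steps out of $K$ suppressed. Then (see \cite{MP})
\begin{equation}\label{eq:spread}
Q^n(x,y)\le C(n^{-1/2}+|K|^{-1})\qquad\text{for }x,y\in K\text{ and }n\ge1.
\end{equation}

\section{Height function in finite volume}\label{sec:finite}

Let $\Lambda$ and $h$ be as in Theorem \ref{thm:dirichlet}, and fix a nonempty set $A\subset\Lambda$. We work in the finite graph formed by the edges with an end in $\Lambda$. All levels in this section are positive integers.

Let $U_k$ be the union of the $k$-clusters meeting $A$, and $W_k$ the union of those meeting $\partial\Lambda$. Let $E_k$ be the event that $h>k$ on $A$. We always have $h<k$ on $W_k$. On $E_k$ we have $h>k$ on $U_k$, so $U_k\subset\Lambda$ and $U_k\cap W_k=\emptyset$. Also $U_k\subset U_j$ on $E_k$ whenever $j\le k$.

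\subsection{High and low clusters stay apart}

The results of this subsection do not use expansion. Set $q=p/(2\Delta+2)$.

\begin{prop}\label{prop:apart}
For all $k>4M$, integers $\ell\ge1$ and $m>0$,
\[
\P\big(E_k,\ |W_{k-4M}\cap B(U_k,\ell)|\ge m\big)\le\exp(-q^\ell m).
\]
\end{prop}

\begin{proof}
Put $r=k-2M$ and $j=k-4M=2r-k$. For a height function $g$, let $I(g)$ and $W(g)$ be the unions of the $j$-clusters of $g$ meeting $A$ and $\partial\Lambda$ respectively.

\medskip\noindent\emph{Step 1: reflection.}
Given $h\in E_k$, let $g$ be obtained by reflecting $U_r$ about $r$. By Lemma \ref{lem:reflect} this map is injective and preserves the boundary values and the $r$-clusters. Clearly $g<j$ on $A$.

An edge which is below $j$ or above $k$, for $g$ or for $h$, lies inside an $r$-cluster. Inside $U_r$, an edge is above $k$ for $h$ exactly when it is below $j$ for $g$. On $W_r$ we have $g=h$. Therefore $I(g)=U_k$ and $W(g)=W_j$. These sets lie in $U_r$ and $W_r$ respectively, so no path of edges below $r$ for $g$ joins them.

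It is thus enough to show that a \emph{uniform} height function $g$ satisfies the following two conditions with probability at most $\exp(-q^\ell m)$. We write $I=I(g)$ and $W=W(g)$.
\begin{enumerate}[(i)]
\item $g<j$ on $A$, the sets $I$ and $W$ are disjoint, and $|W\cap B(I,\ell)|\ge m$.
\item No path of edges below $r$ joins $I$ to $W$.
\end{enumerate}

\noindent\emph{Step 2: revealing the low clusters.}
Condition on $S=I\cup W$ and on the values of $g$ on $S$. This determines $I$ and $W$ and decides (i), which we assume holds. The only further information is that no edge leaving $S$ is below $j$.

By Lemma \ref{lem:reflect}c, the conditional law is as in Lemma \ref{lem:low}. The set $J_v$ is a single point for $v\in S$, an interval with midpoint $j$ for $v\in\partial S$, and $\Z$ otherwise. On $S\cup\partial S$ we have $J_v\subset(-\infty,j+M)=(-\infty,r-M)$.

Choose a maximal family $\gamma_1,\dots,\gamma_N$ of vertex-disjoint simple paths of length at most $\ell$ from $I$ to $W$. A shortest path from $I$ to a vertex of $W\cap B(I,\ell)$ must meet this family. Hence
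\begin{equation}\label{eq:N}
m\le N(\ell+1)(\Delta+1)^\ell\le N(2\Delta+2)^\ell .
\end{equation}

\noindent\emph{Step 3: testing the paths.}
We explore the paths one at a time, starting each from its end in $I$. Suppose we have reached a vertex $u$ whose height is known and less than $r$, and let $v$ be the next vertex. We ask whether $uv$ is below $r$. If it is, we reveal $g(v)$, which is less than $r$, and continue. If it is not, we abandon the path \emph{without revealing $g(v)$}.

In the second case, Lemma \ref{lem:reflect}c shows that $J_v$ is intersected with an interval of midpoint $r$. Before this, $J_v$ was either $\Z$ or lay entirely below $r$. So at every stage the conditional law satisfies the hypothesis of Lemma \ref{lem:low}.

When we start a new path, its vertices in $S\cup\partial S$ have height less than $r-M$. There are at most $\ell$ other vertices on it, and they still have $J_v=\Z$ because the paths are disjoint. By Lemma \ref{lem:low}, with conditional probability at least $p^\ell$ we have $g<r-M/2$ on the whole path. In that case all its edges are below $r$. So (ii) has conditional probability at most $(1-p^\ell)^N$, and \eqref{eq:N} completes the proof.
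\end{proof}

Let $\cF_k$ be the sigma algebra generated by $U_k$ and the values of $h$ on $U_k$. Note that $E_k\in\cF_k$.

\begin{lemma}\label{lem:either}
Let $k>5M$ and $\ell\ge1$. On $E_k$, every $x\in B(U_k,\ell)$ satisfies
\[
\P(x\in U_{k-5M}\cup W_{k-4M}\mid\cF_k)\ge\frac1{2\ell+10}.
\]
\end{lemma}

\begin{proof}
All probabilities and expectations in this proof are conditional on $\cF_k$. We may assume that $x\notin U_k$. A shortest path from $U_k$ to $x$ begins with an edge which is free at $k$, so $|h(x)-k|\le\ell M$.

Let $j\in\{k-5M,k-4M\}$. Every edge with an end in $U_k$ is above $j$, so $B(U_k,1)\subset U_j$. On the event $\{x\notin U_j\cup W_j\}$, reflect the $j$-cluster of $x$ about $j$. This is an involution of that event. It does not change $h$ on $\partial\Lambda$ or on $B(U_k,1)$, so it preserves the conditional law. It changes the sign of $h(x)-j$. Therefore
\[
\E[h(x)]-j=\E[(h(x)-j)1_{x\in U_j}]-\E[(j-h(x))1_{x\in W_j}],
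\]
and both expectations on the right are nonnegative. The two choices of $j$ give
\begin{align*}
\E[h(x)]-(k-5M)&\le(\ell+5)M\,\P(x\in U_{k-5M}),\\
(k-4M)-\E[h(x)]&\le(\ell+5)M\,\P(x\in W_{k-4M}).
\end{align*}
The left sides add up to $M$, so one of the two probabilities is at least $1/(2\ell+10)$.
\end{proof}

\subsection{Growth of the high clusters}

Define
\[
\Pi(k,\lambda)=\P(E_k,\ |U_k|\ge\lambda|A|).
\]

\begin{lemma}\label{lem:step}
There are $\eps,\lambda_*>0$, depending only on $\alpha$ and $\Delta$, such that for $k>5M$ and $\lambda\ge\lambda_*$,
\[
\Pi(k,\lambda)\le(\log\lambda)\Big(\Pi(k-5M,\lambda^{1+\eps})+\exp(-\sqrt\lambda\,|A|)\Big).
\]
\end{lemma}

\begin{proof}
Set
\[
\ell=\Big\lfloor\frac{\log\lambda}{4\log(1/q)}\Big\rfloor,\qquad
m=\frac{\alpha\lambda|A|}2,\qquad
\eps=\frac{\log(1+\alpha/2)}{8\log(1/q)}.
\]
Since $\log(1/q)>4$, for all large $\lambda$ we have
\begin{equation}\label{eq:large}
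4\ell+20\le\log\lambda,\qquad q^\ell m\ge\sqrt\lambda\,|A|,\qquad
\frac{(1+\alpha/2)^\ell}{\log\lambda}-\frac\alpha2\ge\lambda^\eps .
\end{equation}
Let $\cB$ be the event in Proposition \ref{prop:apart}, so that $\P(\cB)\le\exp(-\sqrt\lambda|A|)$. Condition on $\cF_k$, and assume that $E_k$ holds and $|U_k|\ge\lambda|A|$. It suffices to show that with conditional probability at least $1/\log\lambda$, either $\cB$ occurs or $|U_{k-5M}|\ge\lambda^{1+\eps}|A|$.

Let $B=B(U_k,\ell)$. If $|B\cap\partial\Lambda|\ge m$ then $\cB$ occurs. Otherwise the sets $B_i=B(U_k,i)\cap\Lambda$ satisfy
\[
|B_{i+1}|\ge(1+\alpha)|B_i|-m\ge(1+\alpha/2)|B_i|\qquad(0\le i<\ell),
\]
so $|B|\ge(1+\alpha/2)^\ell\lambda|A|$.

Let $Z\in[0,1]$ be the fraction of $B$ lying in $U_{k-5M}\cup W_{k-4M}$. By Lemma \ref{lem:either} and \eqref{eq:large}, its conditional mean is at least $2/\log\lambda$. Hence $Z\ge1/\log\lambda$ with conditional probability at least $1/\log\lambda$. If this happens and $\cB$ does not, then
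\[
|U_{k-5M}|\ge\frac{|B|}{\log\lambda}-m\ge\lambda^{1+\eps}|A|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:growth}
If $t\ge C$ is a multiple of $20$, then
\[
\P(h\ge tM\text{ on }A)\le\exp(-e^{ct}|A|)+e^{Ct^2}\,\Pi\big(tM/4,\exp(e^{ct})\big).
\]
\end{prop}

\begin{proof}
Suppose that $h\ge tM$ on $A$. Then $h\ge(t/2+1)M$ on $B(A,t/2-1)$, so this ball lies in $U_{tM/2}\subset\Lambda$. Its size is at least $\lambda_0|A|$, where $\lambda_0=(1+\alpha)^{t/2-1}$. The probability in question is therefore at most $\Pi(tM/2,\lambda_0)$.

Apply Lemma \ref{lem:step} $t/20$ times, with $\lambda_i=\lambda_0^{(1+\eps)^i}$. Each factor $\log\lambda_i$ is at most $e^{Ct}$, so
\[
\Pi(tM/2,\lambda_0)\le e^{Ct^2}\Big(\Pi(tM/4,\lambda_{t/20})+t\exp(-\sqrt{\lambda_0}\,|A|)\Big).
\]
For large $t$ we have $\lambda_{t/20}\ge\exp(e^{ct})$ and $te^{Ct^2}\exp(-\sqrt{\lambda_0}|A|)\le\exp(-e^{ct}|A|)$.
\end{proof}

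\subsection{Proofs of Theorems \ref{thm:expander} and \ref{thm:dirichlet}}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
We have $\Pi(k,\lambda)=0$ when $\lambda|A|>|\Lambda|$. Round $t$ down to a multiple of $20$, apply Proposition \ref{prop:growth}, and halve $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expander}]
We first find a large low set which can serve as a boundary. Write $m=\med(h)$. The $1$-neighbourhood of $\{h>m+(s+1)M\}$ is contained in $\{h>m+sM\}$. By induction,
\[
|\{h>m+sM\}|\le(1+\alpha)^{-s}n/2
\]
for all integers $s\ge0$, and the same bound holds for $\{h<m-sM\}$. Fix $s=s(\alpha)$ such that both sets have fewer than $\alpha n/8$ vertices.

The set $\{h\le m+sM\}$ has a component with more than $n/2$ vertices. Otherwise some union $S$ of its components would satisfy $n/4\le|S|\le n/2$, while $\partial S\subset\{h>m+sM\}$, contradicting expansion.

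For a vertex $o$, let $K_o$ be its component in $\{h\le h(o)+2sM\}$. Call $o$ \emph{good} if $|K_o|>n/2$ and $h(o)\le m+sM$. Every vertex of the large component with height at least $m-sM$ is good. So there are always at least $n/4$ good vertices.

Fix $o$, normalize $h(o)=0$, and condition on $K_o$ and on the values of $h$ on $B(K_o,1)$. Then $h$ is uniform on $\Lambda=V\setminus B(K_o,1)$, with boundary values at most $(2s+1)M$. If $|K_o|>n/2$, all subsets of $\Lambda$ are $\alpha$-expanding. Let
\[
T=\{h\ge m+(t+3s+1)M\}.
\]
If $o$ is good and $A\subset T$, then $h\ge(t+2s+1)M$ on $A$, and in particular $A\subset\Lambda$. So for $t\ge C$ and $|A|\ge n\exp(-e^{ct})$, Theorem \ref{thm:dirichlet} gives
\[
\P(o\text{ is good},\ A\subset T)\le\exp(-e^{ct}|A|).
\]
Averaging over $o$, we get $\P(A\subset T)\le4\exp(-e^{ct}|A|)$.

Now let $a=\lceil n\exp(-e^{ct/2})\rceil$. There are at most $(en/a)^a\le\exp(a+ae^{ct/2})$ sets of size $a$. Hence $\P(|T|\ge a)\le4\exp(-e^{ct}/2)$ for large $t$, and
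\[
\E|T|\le n\exp(-e^{ct/2})+4n\exp(-e^{ct}/2).
\]
The same argument applies to $-h$, which proves the first assertion. The second follows by a union bound with $t=C\log\log n$.
\end{proof}

\section{Height function in infinite volume}\label{sec:infinite}

In this section $M=1$ and $(\Gamma,\rho)$ is as in Theorem \ref{thm:reversible}. We write $\bE$ and $\Cov$ for expectation and covariance given $(\Gamma,\rho)$.

\subsection{An equivariant limit}

The measures $\mu_\Lambda$ need not converge, even on trees \cite{BKRS}. Following \cite{BKRS}, we use boundary values in $\{0,1\}$ instead. We also add a small external field. Put
\[
\xi_x=|h(x)-\tfrac12|-\tfrac12\in\{0,1,2,\dots\}.
\]
For $s\ge0$, let $\nu_{\Lambda,s}$ be the probability measure on $1$-Lipschitz functions on $\Lambda\cup\partial\Lambda$ with values in $\{0,1\}$ on $\partial\Lambda$, with weights $\exp(-s\sum_x\xi_x)$. It is invariant under $h\mapsto1-h$. We set $\xi=0$ outside $\Lambda$.

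The first item below is the absolute value FKG inequality of \cite{BHM,BKRS}. We recall the proof because of the field.

\begin{lemma}\label{lem:nu}
Under $\nu_{\Lambda,s}$ the following hold.
\begin{enumerate}[a.]
\item Increasing functions of $\xi$ are positively correlated. The law of $\xi$ is stochastically increasing in $\Lambda$ and decreasing in $s$.
\item $\nu_{\Lambda,s}(\xi_x=i+1)\le e^{-s}\nu_{\Lambda,s}(\xi_x=i)$ for all $x$ and $i\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The edges which are not free at $1/2$ form the set $\omega(\xi)=\{uv:\xi_u\vee\xi_v\ge1\}$. So a nonnegative $1$-Lipschitz $\xi$ vanishing outside $\Lambda$ has weight $2^{\kappa(\omega(\xi))}\exp(-s\sum_x\xi_x)$, where $\kappa$ counts components in $\Lambda\cup\partial\Lambda$. The function $\kappa$ is decreasing and supermodular, and
\[
\omega(\xi\vee\xi')=\omega(\xi)\cup\omega(\xi'),\qquad
\omega(\xi\wedge\xi')\subset\omega(\xi)\cap\omega(\xi').
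\]
Hence the FKG inequality applies. Shrinking $\Lambda$ amounts to conditioning on a decreasing event, and raising $s$ to tilting by a decreasing function. This proves item a.

For item b, suppose $h(x)=i+2$, and reflect the $(i+\frac32)$-cluster of $x$ about $i+\frac32$. This cluster lies in $\Lambda$. The map is injective, produces $h(x)=i+1$, and does not increase $\xi$ anywhere. It therefore multiplies the weight by at least $e^s$. Negative heights are handled by symmetry.
\end{proof}

For $s>0$ the variables $\xi_x$ have uniformly geometric tails. So as $\Lambda$ exhausts $\Gamma$, the law of $\xi$ increases to a limit $\nu_s$. The limit does not depend on the exhaustion, hence is equivariant, and Section \ref{sec:rev} applies. Write
\[
\bar\xi_x=\xi_x-\bE\xi_x,\qquad\sigma_x^2=\bE\bar\xi_x^2 .
\]
By item b, the law of $\xi_x$ is a mixture of uniform laws on sets $\{0,\dots,K\}$. Such a uniform law has second moment $K(2K+1)/6$ and variance $K(K+2)/12$. Consequently
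\begin{equation}\label{eq:unimodal}
\bE\xi_x^2\le4\sigma_x^2 .
\end{equation}

\begin{prop}\label{prop:gap}
Almost surely, the law of $\xi$ under $\nu_{\Lambda,0}$ increases to a probability measure $\nu_0$, and $\E\xi_\rho^2\le C$ under $\nu_0$.

Furthermore, let $\varphi$ be a bounded function of $(\Gamma,x)$, and let $\theta\ge0$ be nondecreasing and $1$-Lipschitz. Then under $\nu_0$ the function $f_x=\varphi_x\big(\theta(\xi_x)-\bE\theta(\xi_x)\big)$ satisfies
\begin{equation}\label{eq:gap}
(1-\beta)\|f\|^2\le\cE(f),\qquad\|H_uf\|\le e^{-(1-\beta)u}\|f\|.
\end{equation}
\end{prop}

\begin{proof}
Under $\nu_{\Lambda,s}$ we have $-\frac{d}{ds}\bE\xi_\rho=\sum_y\Cov(\xi_\rho,\xi_y)$, and every term is nonnegative. Integrate over $s>s_0$, and use Fatou's lemma and Lemma \ref{lem:nu}b. This gives
\[
\int_{s_0}^\infty\chi(s)\,ds<\infty\quad\text{for all }s_0>0,\qquad\text{where }\chi(s):=\E\sum_y\Cov_{\nu_s}(\xi_\rho,\xi_y).
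\]
In particular $\chi(s)<\infty$ for almost every $s$. Work under $\nu_s$ for such an $s$.

Both $\theta(i)$ and $i-\theta(i)$ are nondecreasing, so $0\le\Cov(\theta(\xi_x),\theta(\xi_y))\le\Cov(\xi_x,\xi_y)$. By \eqref{eq:cheeger},
\[
|\langle f,P^nf\rangle|\le\|\varphi\|_\infty^2\sqrt\Delta\,\chi(s)\,\beta^n\qquad\text{for all }n.
\]
The spectral measure of $f$ with respect to $P$ is therefore supported on $[-\beta,\beta]$. Equivalently,
\begin{equation}\label{eq:moments}
\langle f,P^{2n}f\rangle\le\beta^{2n}\|f\|^2\qquad\text{for all }n,
\end{equation}
a bound in which $\chi(s)$ no longer appears. It implies \eqref{eq:gap} under $\nu_s$.

Take $f=\bar\xi$. Since $\xi$ is $1$-Lipschitz, $\cE(\bar\xi)\le1/2$. Then \eqref{eq:unimodal} gives $\E\xi_\rho^2\le2/(1-\beta)$.

Now let $s\downarrow0$ through values with $\chi(s)<\infty$. The limits in $\Lambda$ and in $s$ are both increasing, so they commute. Thus $\nu_0$ exists, is the increasing limit of $\nu_s$, and satisfies the same moment bound. By monotone and dominated convergence, \eqref{eq:unimodal} and \eqref{eq:moments} hold under $\nu_0$, and hence so does \eqref{eq:gap}.
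\end{proof}

By Holley's inequality, $h$ is stochastically larger under $\nu_{\Lambda,0}$ than under $\mu_\Lambda$. As $\mu_\Lambda$ is symmetric, Proposition \ref{prop:gap} already proves localization.

\subsection{Height function percolation}

We next show that a random walk started from any event of probability $\delta$ finds low vertices within time $O(\log(2/\delta))$.

\begin{lemma}\label{lem:escape}
There is an integer $K=K(\alpha,\Delta)$ with the following property under $\nu_0$. Let $F\in\cH$ be an indicator function with mean $\delta>0$. Then for some $u\le C\log(2/\delta)$,
\[
\langle F,H_u1_{\xi\ge K}\rangle\le\delta/10 .
\]
\end{lemma}

\begin{proof}
Let $K=J^2$, where the integer $J$ is to be chosen. Put $\theta_x=\min(\xi_x/K,1)$ and $g_x=\bE\theta_x$. We claim that every bounded function $\varphi$ of $(\Gamma,x)$ satisfies
\begin{equation}\label{eq:hardy}
\langle\varphi^2,g\rangle\le C\cE(\varphi)+CJ^{-1}\|\varphi\|^2 .
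\end{equation}
By \eqref{eq:unimodal}, $g\le2/J+1_{\sigma\ge J}$. Let $\zeta=\bar\xi/(J+\sigma)$. Then $\bE\zeta_x^2\le1$ always, and $\bE\zeta_x^2\ge1/4$ if $\sigma_x\ge J$. For neighbours $x,y$ we have $\bE(\bar\xi_x-\bar\xi_y)^2\le1$ and $|\sigma_x-\sigma_y|\le1$, so $\bE(\zeta_x-\zeta_y)^2\le4/J^2$. Applying \eqref{eq:gap} to $\varphi\zeta$,
\[
\langle\varphi^2,1_{\sigma\ge J}\rangle\le4\|\varphi\zeta\|^2\le\frac{4\,\cE(\varphi\zeta)}{1-\beta}
\le\frac{8\,\cE(\varphi)+16J^{-2}\|\varphi\|^2}{1-\beta}.
\]
This proves \eqref{eq:hardy}.

Now let $f_u=H_u(\bE F+\delta)$. This is a function of $(\Gamma,x)$ with mean $2\delta$ and values in $[\delta,2]$. The inequality $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$ gives
\[
\frac{d}{du}\E[f_u\log f_u]\le-4\,\cE(\sqrt{f_u}).
\]
Also $2\delta\log(2\delta)\le\E[f_u\log f_u]\le2\delta\log2$. So for every $T>0$ there is $u\in[T,2T]$ with $\cE(\sqrt{f_u})\le\delta\log(1/\delta)/T$. For this $u$, we use \eqref{eq:gap} for $\theta-g$ and \eqref{eq:hardy} for $\varphi=\sqrt{f_u}$:
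\begin{align*}
\langle F,H_u1_{\xi\ge K}\rangle
&\le\langle F,H_u(\theta-g)\rangle+\langle f_u,g\rangle\\
&\le e^{-(1-\beta)T}+\frac{C\delta\log(1/\delta)}T+\frac{C\delta}J .
\end{align*}
It remains to take $J$ large, and $T$ a large multiple of $\log(2/\delta)$.
\end{proof}

\begin{prop}\label{prop:perc}
Let $k=K+5$. For an integer $\lambda\ge1$, let $F_x$ be the indicator that $x$ lies in a component of $\{\xi\ge k\}$ with at least $\lambda$ vertices. Then $\E F_\rho\le C\lambda^{-c}$ under $\nu_0$.
\end{prop}

\begin{proof}
Assume that $\delta=\E F_\rho>0$, and take $u$ from Lemma \ref{lem:escape}. We will show that a large high cluster typically has many points of a low boundary cluster nearby, and then apply Proposition \ref{prop:apart}.

Let $Q$ be the lazy random walk in which a step is suppressed unless both its ends lie in $\{\xi\ge k\}$. It is self-adjoint on $\cH$, and $QF=F$. Hence
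\[
\langle F,Q^\lambda H_u1_{\xi\ge K}\rangle\le\delta/10 .
\]
Starting from $\rho$, take $\lambda$ steps of $Q$, and then run the continuous time simple random walk for time $u$. Let $\pi(y)$ be the probability that the second stage makes at most $\ell:=\lceil10u\rceil+1$ jumps and ends at $y$.

The total mass of $\pi$ is at least $9/10$. When $F_\rho=1$, the measure $\pi$ is determined by $\Gamma$ and the component of $\rho$, and is supported within distance $\ell$ of that component. Moreover $\sum_zH_u(z,y)\le\Delta$ for every $y$, so \eqref{eq:spread} gives
\begin{equation}\label{eq:pi}
\max_y\pi(y)\le C\lambda^{-1/2}\qquad\text{when }F_\rho=1.
\end{equation}

Now sample $h$ from $\nu_{\Lambda,0}$ with $\Lambda=B(\rho,R)$. Use the notation of Section \ref{sec:finite} with $A=\{\rho\}$, and put $j=k-4=K+1$. Let $D$ be the event that $F_\rho=1$ and $h(\rho)>0$. On $D$ we have $h(\rho)>k$, and the component of $\rho$ in $\{\xi\ge k\}$ is $U_k$. Both $F_\rho$ and $\pi$ are local functions of $\xi$. By the symmetry $h\mapsto1-h$, as $R\to\infty$,
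\[
\P(D)=\frac\delta2+o(1),\qquad
\E\big[1_D\,\pi(\{h\ge j\})\big]\le\frac\delta{20}+o(1).
\]

Suppose that $D$ holds, $h(y)<j$ and $y\notin W_j$. Reflect the $j$-cluster of $y$ about $j$. This map is injective and produces $h(y)>j$. It does not change $U_k$, since $h\ge k>j$ on $B(U_k,1)$. So it preserves $D$ and $\pi$. Summing over $y$,
\[
\E\big[1_D\,\pi(W_j^c)\big]\le2\,\E\big[1_D\,\pi(\{h\ge j\})\big]\le\frac\delta{10}+o(1).
\]
By Markov's inequality, for large $R$ the event $D\cap\{\pi(W_j)\ge2/5\}$ has probability at least $\delta/4$. On this event, \eqref{eq:pi} gives $|W_j\cap B(U_k,\ell)|\ge c\sqrt\lambda$.

Condition on $\Gamma$ and the boundary values, and apply Proposition \ref{prop:apart} to $h-1$. We obtain
\[
\delta/4\le\exp(-cq^\ell\sqrt\lambda).
\]
Since $\ell\le C\log(2/\delta)$, this yields $c(\delta/2)^C\sqrt\lambda\le\log(4/\delta)\le4/\delta$, and the claim follows.
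\end{proof}

\subsection{Proof of Theorem \ref{thm:reversible}}

\begin{proof}
Let $k$ be as in Proposition \ref{prop:perc}. Let $L_\lambda$ be the event that $\rho$ lies in a component of $\{h>k\}$ with at least $\lambda$ vertices. This event is increasing in $h$, and it implies $F_\rho=1$, which is increasing in $\xi$. By Holley's inequality and Lemma \ref{lem:nu}a,
\[
\mu_\Lambda(L_\lambda)\le\nu_{\Lambda,0}(L_\lambda)\le\nu_0(F_\rho=1)
\]
for every $\Lambda$. Therefore
\begin{equation}\label{eq:L}
\E\Big[\sup_\Lambda\mu_\Lambda(L_\lambda)\Big]\le C\lambda^{-c}.
\end{equation}
The events $L_\lambda$ are local and decrease with $\lambda$. So almost surely, in every subsequential limit, $\rho$ does not lie in an infinite component of $\{h>k\}$. The same holds at every vertex, and for $-h$. This proves the second assertion.

For the first, take $A=\{\rho\}$ in Proposition \ref{prop:growth}; if $\rho\notin\Lambda$ there is nothing to prove. When $t/4\ge k$ we have $\Pi(t/4,\lambda)\le\mu_\Lambda(L_\lambda)$. By \eqref{eq:L}, for large $t$ divisible by $20$,
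\[
\E\Big[\sup_\Lambda\mu_\Lambda(|h(\rho)|\ge t)\Big]\le2\exp(-e^{ct})+Ce^{Ct^2}\exp(-ce^{ct}).
\]
The result follows on adjusting the constants.
\end{proof}

\section{Delocalization on a nonamenable graph}\label{sec:example}

\subsection{The construction}

Let $H$ be the $7$-regular planar triangulation, rooted at $\rho$. Let $\cA_0=B(\rho,1)$, and for $n\ge1$ let $\cA_n=\{v:2^n\le d_H(\rho,v)<2^{n+1}\}$. Call the vertices of $\cA_n$ \textbf{even} or \textbf{odd} according to the parity of $n$.

Fix a large integer $D$. Replace each vertex $v$ of $H$ by a clique $Q_v$, which has one vertex if $v$ is even and $D^2$ vertices if $v$ is odd. Replace each edge $uv$ by $D$ \textbf{middle vertices}, each adjacent to all of $Q_u\cup Q_v$. Call the resulting graph $\Gamma$. It has bounded degree and is quasi-isometric to $H$. Since nonamenability is a quasi-isometry invariant of bounded degree graphs, $\Gamma$ is nonamenable.

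A large clique typically uses two consecutive heights, and so behaves like one vertex of half-integer height. To exploit this we enlarge the class of models. A \textbf{system} is a finite connected graph with a variable $w_a$ at each vertex and a constraint $|w_a-w_b|\le M_{ab}$ on each edge. Each variable has a prescribed \textbf{type}: it ranges over $\Z$ or over $\Z+\frac12$. One integer variable is fixed to be $0$.

Lemma \ref{lem:reflect}a,b holds for systems, with $M_{ab}$ in place of $M$. Reflection about a level in $\frac12\Z$ preserves types.

\begin{lemma}\label{lem:mode}
Suppose that $w_a$ and $w_b$ have the same type, and that $|w_a-w_b|\le2$ in every solution of a system. Then $w_a=w_b$ in at least one fifth of the solutions.
\end{lemma}

\begin{proof}
Regard solutions modulo integer constants. If $w_a-w_b=i>0$, let $k=w_b+i/2$ and reflect the $k$-cluster of $a$ about $k$. This cluster does not contain $b$, so we obtain a solution with $w_a=w_b$. For fixed $i$ the map is injective, because $k$ and the cluster can be recovered from the image. Negative $i$ is handled by symmetry.
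\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

\begin{proof}
We may assume that $R$ is large. Let $N=\lfloor\log_2R\rfloor-4$, so that $\Lambda$ contains the part of $\Gamma$ coming from $\cA_0,\dots,\cA_{N+1}$. After merging the vertices outside $\Lambda$, the measure $\mu_\Lambda$ is uniform on the solutions of a system. For even $v$ put $w_v=h(v)$. We sum out variables in two stages, introducing auxiliary marks in the manner of Edwards and Sokal \cite{ES}.

\medskip\noindent\emph{Step 1: the cliques.}
Let $v$ be an odd vertex in $\cA_1\cup\dots\cup\cA_N$. Let $Y_v$ be the set of $7D$ middle vertices adjacent to $Q_v$, and let $o_v=\max_{Y_v}h-\min_{Y_v}h$. The number of ways to extend $h$ to $Q_v$ is $2^{D^2+1}-1$, $2^{D^2}$ or $1$ when $o_v$ is $0$, $1$ or $2$, and is zero otherwise. In all cases it equals
\[
(2^{D^2}-1)\,\#\{w_v\in\Z+\tfrac12:\ |h(a)-w_v|\le\tfrac12\text{ for all }a\in Y_v\}+1_{o_v\le2}.
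\]
Expand the product over $v$. Mark $v$ as \emph{sound} if the first term is chosen, and then retain the variable $w_v$. Otherwise mark it as \emph{defective}. Even vertices are always sound. Given the marks, we again have a uniform solution of a system.

Fix all marks except that of $v$. By repeated use of Lemma \ref{lem:mode}, a fraction at least $5^{-7D}$ of the solutions with $o_v\le2$ have $o_v=0$. So $v$ is defective with conditional probability at most
\[
\eps_1=5^{7D}/(2^{D^2}-1).
\]

\noindent\emph{Step 2: the middle vertices.}
Condition on these marks. Consider an edge $uv$ of $H$ whose ends are sound and lie in the same $\cA_n$, with $n\le N$. Summing over its middle vertices gives the weight $(3-|w_u-w_v|)_+^D$ for even $n$, and $(2-|w_u-w_v|)_+^D$ for odd $n$. Both weights can be written as
\[
\sum_{i=0}^2a_i1_{|w_u-w_v|\le i},\qquad\text{with }a_i\ge0\text{ and }a_0\ge\big((3/2)^D-1\big)(a_1+a_2).
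\]
Expand again, mark each such edge with the chosen $i$, and call it \emph{tight} if $i=0$. By Lemma \ref{lem:mode}, given all the other marks, it fails to be tight with probability at most
\[
\eps_2=5/\big((3/2)^D-1\big).
\]

\noindent\emph{Step 3: tight circuits.}
Take any $L$ edges of $H$ inside $\cA_n$, where $n\le N$. They include at least $L/13$ vertex-disjoint edges. So the probability that none of them is tight is at most $\eta^L$, where $\eta=(2\eps_1+\eps_2)^{1/13}$. This tends to $0$ as $D\to\infty$.

Let $2\le n\le N$, and suppose that no circuit of tight edges in $\cA_n$ surrounds $\rho$. By planar duality, there is then a self-avoiding dual path crossing $2^{n-1}$ edges of $\cA_n$, none of them tight. There are at most $7^{2^{n+1}+1}3^{2^{n-1}}$ such paths. We fix $D$ so large that the resulting union bound is at most $e^{-2^n}$.

Let $n_0=\lceil N/2\rceil$. With probability at least $1-1/N$, each of $\cA_{n_0},\dots,\cA_N$ contains a tight circuit surrounding $\rho$.

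\medskip\noindent\emph{Step 4: independent signs.}
Condition on marks for which this happens, and choose nested tight circuits $\gamma_{n_0},\dots,\gamma_N$. The variables on $\gamma_n$ have a common value $z_n$. It is an integer for even $n$ and a half-integer for odd $n$. Thus $|z_n-z_{n+1}|\ge1/2$.

No constraint links a variable strictly inside $\gamma_n$ to one strictly outside. So reflecting everything inside $\gamma_n$ about $z_n$ preserves the conditional law. Write
\[
h(\rho)=(h(\rho)-z_{n_0})+\sum_{n=n_0}^{N-1}(z_n-z_{n+1})+z_N .
\]
These reflections, together with $w\mapsto-w$, generate all changes of sign of the terms on the right. Given the absolute values of the terms, their signs are therefore independent and uniform.

At least $N/2-1$ of the terms have absolute value at least $1/2$. By the Erd\H os--Littlewood--Offord inequality \cite{Er}, $h(\rho)$ takes any given value with conditional probability at most $C/\sqrt N$. The theorem follows.
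\end{proof}

\begin{remark}\label{rmk:sharp}
Choosing all signs positive in Step 4 gives $\mu_\Lambda(h(\rho)\ge N/5)\ge2^{-N}$ for large $N$. For $\Lambda=B(\rho,R)$, the number $N$ is of order $\log\log|\Lambda|$. So on this graph the double exponential bound of Theorem \ref{thm:dirichlet} fails at some height $t$ of order $\log\log|\Lambda|$.
\end{remark}

\section{Extensions and open questions}

For zero boundary condition on a nonamenable graph, Theorem \ref{thm:dirichlet} bounds the variance of a $1$-Lipschitz function at a vertex by $C(\log\log|\Lambda|)^2$. Section \ref{sec:example} gives an example in which it is at least $c\log\log|\Lambda|$. We expect the example to be the worst case.

\begin{conjecture}
On an $\alpha$-nonamenable graph, the variance of $h(v)$ under $\mu_\Lambda$ is at most $C\log\log|\Lambda|$ whenever $|\Lambda|\ge3$.
\end{conjecture}

The graph of Theorem \ref{thm:example} is not planar, because it contains large cliques. We do not know whether Lipschitz functions can be delocalized on a nonamenable planar triangulation of bounded degree.

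Section \ref{sec:infinite} relies on the absolute value FKG inequality, which is why Theorem \ref{thm:reversible} is restricted to $M=1$. It would be interesting to extend it to all $M$, and to nonunimodular transitive graphs. It is also natural to ask whether the constants in Theorem \ref{thm:expander} can be made independent of the degree for regular graphs with a fixed spectral gap.

\begin{thebibliography}{99}\small

\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete}, 43, 1978.

\bibitem{AKS} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Largest random component of a $k$-cube. \emph{Combinatorica}, 2, 1982.

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.}, 12, 2007.

\bibitem{ABS} N.~Alon, I.~Benjamini, and A.~Stacey. Percolation on finite graphs and isoperimetric inequalities. \emph{Ann. Probab.}, 32, 2004.

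\bibitem{BHM} I.~Benjamini, O.~H\"aggstr\"om, and E.~Mossel. On random graph homomorphisms into $\Z$. \emph{J. Combin. Theory Ser. B}, 78, 2000.

\bibitem{BYY} I.~Benjamini, A.~Yadin, and A.~Yehudayoff. Random graph-homomorphisms and logarithmic degree. \emph{Electron. J. Probab.}, 12, 2007.

\bibitem{BKRS} N.~Butler, K.~Krishnan, G.~Ray, and Y.~Spinka. On the local convergence of integer-valued Lipschitz functions on regular trees. arXiv:2410.05542, 2024.

\bibitem{CPST} N.~Chandgotia, R.~Peled, S.~Sheffield, and M.~Tassy. Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$. \emph{Comm. Math. Phys.}, 387, 2021.

\bibitem{CP} O.~Cohen-Alloro and R.~Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. \emph{Ann. Appl. Probab.}, 30, 2020.

\bibitem{DP} D.~Dong and J.~Park. Range of random $\Z$-homomorphisms on weak expanders. arXiv:2604.03119, 2026.

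\bibitem{ES} R.~G. Edwards and A.~D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D}, 38, 1988.

\bibitem{Er} P.~Erd\H os. On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.}, 51, 1945.

\bibitem{EHMPS} H.~G. Evertz, M.~Hasenbusch, M.~Marcu, K.~Pinn, and S.~Solomon. Stochastic cluster algorithms for discrete Gaussian (SOS) models. \emph{Phys. Lett. B}, 254, 1991.

\bibitem{GM} A.~Glazman and I.~Manolescu. Uniform Lipschitz functions on the triangular lattice have logarithmic variations. \emph{Comm. Math. Phys.}, 381, 2021.

\bibitem{HS} A.~Heller and Y.~Spinka. Random homomorphisms and Lipschitz functions on trees. arXiv:2606.29426, 2026.

\bibitem{KLP} R.~A. Krueger, L.~Li, and J.~Park. Lipschitz functions on weak expanders. Preprint, 2024.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

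\bibitem{MP} B.~Morris and Y.~Peres. Evolving sets, mixing and heat kernel bounds. \emph{Probab. Theory Related Fields}, 133, 2005.

\bibitem{PSYtree} R.~Peled, W.~Samotij, and A.~Yehudayoff. Grounded Lipschitz functions on trees are typically flat. \emph{Electron. Commun. Probab.}, 18, 2013.

\bibitem{PSY} R.~Peled, W.~Samotij, and A.~Yehudayoff. Lipschitz functions on expanders are typically flat. \emph{Combin. Probab. Comput.}, 22, 2013.

\bibitem{Ray} G.~Ray. Double dimers on planar hyperbolic graphs via circle packings. arXiv:2406.12188, 2024.

\end{thebibliography}
\end{document}
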